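\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\epsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The Stability of Conical Shocks at Arbitrary Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two irrotational compressible flows with a shock of finite strength: the steady three-dimensional flow past a pointed body, and the unsteady flow driven by an expanding piston in two or three dimensions. We show that every Taylor--Maccoll flow which is supersonic behind its conical shock, and every self-similar piston flow, is nonlinearly stable under small perturbations of the body and of the gas ahead of the shock. The perturbations need not be symmetric and need not decay, and the solution is constructed from the vertex to infinity. Earlier global results required a large Mach number or a fast piston. The proof combines a scaling multiplier tilted across the shock, following Ginsberg and Rodnianski, with the observation that the translation mode of the background flow is a positive supersolution of the linearized problem.
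\end{abstract}

\tableofcontents

\section{Introduction}

We study irrotational motions of a gas whose pressure is a smooth function $P(\rho)$ of the density, with $P'>0$ and $P''\ge 0$. The sound speed $c$ and the enthalpy $h$ are given by $c^2=P'$ and $h'=c^2/\rho$. A steady flow in $\R^3$ with velocity $\nabla\Phi$ obeys
\begin{equation}\label{steady}
\dv(\rho\nabla\Phi)=0,\qquad \tfrac12|\nabla\Phi|^2+h(\rho)=\text{const},
\end{equation}
and an unsteady flow in $\R^d$, $d=2,3$, obeys
\begin{equation}\label{unsteady}
\pa_t\rho+\dv(\rho\nabla\Phi)=0,\qquad \pa_t\Phi+\tfrac12|\nabla\Phi|^2+h(\rho)=\text{const}.
\end{equation}
Once the density is eliminated, either system becomes a single equation
\begin{equation}\label{eq}
\pa_\alpha H^\alpha(\pa\Phi)=0 .
\end{equation}
This is a quasilinear wave equation in the unsteady case, and also in the steady case wherever the flow is supersonic. A shock is a hypersurface, with conormal $\nu$, across which
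\begin{equation}\label{RH}
[\Phi]=0,\qquad [H^\alpha(\pa\Phi)]\,\nu_\alpha=0,
\end{equation}
and across which the gas is compressed.

When a uniform supersonic stream meets a sufficiently sharp circular cone head on, a conical shock attaches to the vertex. Between the cone and the shock the potential is homogeneous of degree one and is found from an ordinary differential equation. This is the flow of Taylor and Maccoll \cite{TM}; see also \cite{CF}. Its unsteady counterpart, the flow outside a sphere which expands at constant speed into gas at rest, is due to Taylor \cite{Taylor}. No real body is an exact cone. One would therefore like to know whether these configurations, with their single smooth shock, persist out to infinity when the body or the stream is disturbed.

For potential flow the answer is known to be positive in the hypersonic regime. This was shown by Chen, Xin and Yin \cite{CXY} in axial symmetry. Li, Witt and Yin removed the symmetry, both for the cone at large Mach number \cite{LWY1} and for a fast piston \cite{LWY2}. In these works the large parameter serves to expand the background flow, and the sign conditions needed in the estimates are checked on the expansion. To our knowledge the global problem has remained open at moderate Mach numbers. The purpose of this paper is to solve it in the whole range in which it is hyperbolic.

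The following is a rough form of Theorems \ref{main} and \ref{asymp}.

\begin{theorem}\label{rough}
Fix a Taylor--Maccoll solution of \eqref{steady} which is supersonic between the cone and the shock, or any self-similar piston solution of \eqref{unsteady}. Let $\tau$ denote the distance to the vertex in the first case and the time in the second. Perturb the body and the flow ahead of the shock by amounts which are small in a scale-invariant norm, with no assumption of symmetry or decay.
\begin{itemize}
\item The perturbed problem has a solution for $0<\tau<\infty$ with one attached shock and no other singularity. It stays close to the background flow, and it is the only solution which does so.
\item There is $\mu>1$ such that, if the perturbation vanishes for large $\tau$, the velocity and density converge to those of the background at the rate $\tau^{-\mu}$. The distance between the two shocks is then $O(\tau^{1-\mu})$, and so tends to zero.
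\item If the perturbation becomes conical as $\tau\to\infty$, as it does for a body asymptotic to a slightly yawed or non-circular cone, the solution converges to the corresponding conical flow.
\end{itemize}
\end{theorem}

There is no restriction on the Mach number, the piston speed or the strength of the shock, and the gas need not be polytropic. In Theorem \ref{cauchy} we also continue for all $\tau$ a nearby flow which is given on an initial slab. In Proposition \ref{unique} we show that a given stream and cone admit at most one supersonic Taylor--Maccoll flow.

\subsection{Strategy of the proof}

The background is invariant under the scaling field $S=x^\alpha\pa_\alpha$. Behind the shock $S$ is timelike for the acoustical metric. Taking $S=\pa_s$ turns the linearized equation into a wave equation on a fixed compact manifold, in which the expansion of the region appears as a damping term. Three issues remain.

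\subsubsection*{Issue (a): The flux through the shock}
The shock is timelike as seen from behind, and the jump conditions do not control the angular derivatives of the solution along it. Ginsberg and Rodnianski \cite{GR} met this difficulty in their proof of Landau's law for weak spherical shocks. They resolved it with multipliers modelled on the scaling field, chosen to point out of the region through the shock, so that the angular flux has a favorable sign and the jump conditions need only account for the remaining terms. We use the same device, with a multiplier $S+a_2y\pa_y$, where $y$ is a coordinate across the shock layer. It controls all first derivatives on the shock, which is what the nonlinear boundary condition requires.

\subsubsection*{Issue (b): The position of the shock}
As in \cite{GR}, we regard the front as a modulation parameter which is tied to the potential by $[\Phi]=0$. Near the shock our unknown $\eta$ is the distance by which a level set of $\Phi-\Phi^-$ has moved in a fixed direction $\be$. Here $\Phi^-$ is the potential ahead of the shock, and $\be$ is the direction of the stream, or of time. This is a localized form of the partial hodograph transformation of Majda and Thomann \cite{MT}, and it loses no derivatives.

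\subsubsection*{Issue (c): The terms of order zero}
The background is not constant, so moving the shock produces an undifferentiated term in the linearized jump condition. This term is not small. In \cite{LWY1} it is estimated by a Hardy inequality on the shock, for large Mach number. Our observation is that it can be removed exactly. Translating the whole background along $\be$ changes neither the equation nor the state ahead of the shock. Hence
\[
\Lambda=\be\cdot(\pa\bar\Phi^--\pa\bar\Phi),
\]
where bars denote the background, solves the linearized equation and the linearized jump conditions. It violates only the condition on the body. Because the gas continues to be compressed on its way from the shock to the body, $\Lambda$ is positive and increases toward the body. If the perturbation of the potential is written as $\Lambda\eta$, the terms of order zero disappear from the equation and from the shock, and one with a good sign appears on the body. Division by a positive solution is Jacobi's classical device from the calculus of variations. What matters here is that the required signs hold for every background flow.

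\subsection{Further background on the problem and related results}

The local theory of shock fronts for \eqref{eq} is due to Majda and Thomann \cite{MT}, and local existence near the vertex of a pointed body to Chen \cite{Chen}. The global study of conical shocks began with Lien and Liu \cite{LL}, who used the Glimm scheme for axisymmetric flow past a thin cone at large Mach number. Further axisymmetric results, all for large Mach number, are in \cite{CXY,CY,WZ,HZ,CKZ}. Some of these treat bodies which are rougher, or farther from a cone, than ours. Without symmetry, Xin and Yin \cite{XY} treated a modified boundary condition on the cone. The works \cite{LWY1,LWY2}, which impose the physical slip condition, are the closest to this paper. See also Godin \cite{Godin} for global shocks in high dimensions or in special domains.

The situation near a constant state is different. There sound waves escape to infinity and steepen, so that small compactly supported irrotational disturbances break down \cite{KWYY}. Global solutions are known when the outgoing waves are rarefactive \cite{Wang,ASY} or already contain shocks \cite{GR}. In our setting every sound wave is confined between the body and the shock, and it decays before it can steepen.

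\subsection{Further developments}

Our results concern the jump conditions \eqref{RH} of potential flow. For the full Euler equations a curved shock creates vorticity and entropy gradients, which accumulate along the body, and we make no claim about that problem. We also do not treat attached shocks behind which the flow is partly or wholly subsonic. Finally, our constants depend on the background, and we do not track them as the shock becomes weak.

\section{Notation and definitions}

\subsection{A common form of the two problems}

Points of $\R^{1+d}$ are denoted by $x$. We use coordinates $(\tau,\theta,\omega)$, with $\omega\in\Sp^{d-1}$, as follows.
\begin{itemize}
\item \emph{The cone.} Here $d=2$ and $x\in\R^3$. We let $\tau=|x|$, let $\theta$ be the angle from the direction $\be$ of the stream, and let $\omega$ be the azimuth. We set $\Pi=\mathrm{Id}$ and $W_0=0$. The background ahead of the shock has gradient $p^-=q\be$, with $q>0$.
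\item \emph{The piston.} Here $d\in\{2,3\}$ and $x=(t,x')$. We let $\tau=t$, $\theta=|x'|/t$ and $\omega=x'/|x'|$. We let $\Pi$ be the projection onto the space variables, and set $W_0=\be=\pa_t$ and $p^-=0$.
\end{itemize}
In both cases $S=\tau\pa_\tau$. With $p=\pa\Phi$, Bernoulli's law reads $h(\rho)+W_0\cdot p+\frac12|\Pi p|^2=\text{const}$, and
\begin{equation}\label{Hg}
W=W_0+\Pi p,\qquad H=\rho W,\qquad g:=\frac{\pa H}{\pa p}=\rho\,\big(\Pi-c^{-2}\,W\otimes W\big).
\end{equation}
The gas slips along a surface with conormal $\nu$ if $W\cdot\nu=0$. Note that
\begin{equation}\label{conormal}
W\cdot\nu=0\quad\Longrightarrow\quad g\nu=\rho\,\Pi\nu .
\end{equation}

\begin{definition}
A \emph{background flow} is a solution $\bar\Phi=\tau U(\theta)$ of \eqref{eq} on $\theta_0\le\theta\le\theta_1$ with the following properties. It is joined to $\bar\Phi^-=p^-\cdot x$ by a shock on $\{\theta=\theta_1\}$. The number $\theta_0$ is the largest value of $\theta<\theta_1$ at which $W\cdot d\theta=0$. In the case of the cone, we require also that $\theta_1<\pi/2$ and that $|\pa\bar\Phi|>c$ on $[\theta_0,\theta_1]$.
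\end{definition}

We fix a background flow, extend $U$ slightly beyond $[\theta_0,\theta_1]$ by its differential equation, and write $\bar g=g(\pa\bar\Phi)$. The next lemma, proved in Appendix \ref{app}, contains all the information about the background that we use.

\begin{lemma}\label{bg}
Every background flow has the following properties.
\begin{enumerate}
\item On $[\theta_0,\theta_1]$ we have $\bar g(d\theta,d\theta)>0$, and the restriction of $\bar g$ to the span of $d\tau$ and $d\theta$ has negative determinant.
\item On the shock, $\pa\bar\Phi-p^-$ is a positive multiple of $d\theta$, and $H(\pa\bar\Phi)-H(p^-)$ is a positive multiple of $S$.
\item The function $\Lambda(\theta)=\be\cdot(p^--\pa\bar\Phi)$ satisfies $\Lambda>0$ and $\Lambda'<0$ on $[\theta_0,\theta_1]$.
\end{enumerate}
\end{lemma}

\begin{definition}[The perturbed problem]\label{problem}
Let $b(s,\omega)$ and $\varphi(s,\theta,\omega)$ be smooth, where $s\in\R$ and $\theta$ ranges over a fixed neighborhood of $[\theta_0,\theta_1]$. Set $\Phi^-=p^-\cdot x+\tau\varphi(\log\tau,\theta,\omega)$. A solution with data $(b,\varphi)$ is a pair $(\zeta,\Phi)$ of class $C^2$ such that $\Phi$ solves \eqref{eq} in
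\[
D=\{\tau>0,\ \ \theta_0+b(\log\tau,\omega)\le\theta\le\theta_1+\zeta(\log\tau,\omega)\},
\]
the gas slips along the inner boundary, and \eqref{RH} holds between $\Phi$ and $\Phi^-$ on the outer boundary.
\end{definition}

We never use an equation for $\Phi^-$. When $\Phi^-$ solves \eqref{eq} ahead of the shock, $\Phi^-$ and $\Phi$ together form a weak solution.

\subsection{Coordinates adapted to the scaling field}\label{coords}

Set
\[
s=\log\tau+\sigma(\theta),\qquad y=\frac{\theta-\theta_0}{\theta_1-\theta_0},\qquad\text{where}\quad
\sigma'=-\frac{\bar g(d\log\tau,d\theta)}{\bar g(d\theta,d\theta)},\quad\sigma(\theta_0)=0 .
\]
The quotient depends only on $\theta$, by symmetry and homogeneity. The background region is now the image of a map $\bar x(s,y,\omega)=e^s\bar x(0,y,\omega)$ defined on
\[
\cC=\R\times M,\qquad M=[0,1]\times\Sp^{d-1}.
\]
The body is $\{y=0\}$, the shock is $\{y=1\}$, and $S=\pa_s$. We give $\cC$ the product metric. From now on $\nabla$ is its connection, in all $d+1$ directions, while $\nabla_\omega$ and $\Delta_\omega$ act on the sphere.

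By construction $\bar g(ds,dy)=0$, and so $\bar g(ds,ds)<0$ by Lemma \ref{bg}(1). The background velocity has no component along the spheres. By \eqref{Hg}, the angular directions are therefore orthogonal to $ds$ and $dy$, and $\bar g$ is positive on them. The components of $\bar g$ are homogeneous of degree $-2$, and $dx=e^{(d+1)s}\varpi(y)\,ds\,dy\,d\omega$ with $\varpi>0$.

Differentiating \eqref{eq} in the direction $\be$ gives $\dv(\bar g\,\pa\Lambda)=0$. Hence, for any function $\eta$,
\begin{equation}\label{ground}
\Lambda\dv\big(\bar g\,\pa(\Lambda\eta)\big)=\dv(\Lambda^2\bar g\,\pa\eta)=-e^{-2s}\varpi^{-1}L\eta,
\end{equation}
where
\begin{equation}\label{L}
L\eta=\alpha_0\big(\pa_s^2\eta+(d-1)\pa_s\eta\big)-\pa_y(\alpha_1\pa_y\eta)-\alpha_2\Delta_\omega\eta,
\end{equation}
and $\alpha_0,\alpha_1,\alpha_2$ are smooth positive functions of $y$.

Two constants will enter the boundary conditions. The first is
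\[
\kappa=-\pa_y\Lambda/\Lambda\,\big|_{y=0},
\]
which is positive by Lemma \ref{bg}(3). For the second, let
\[
G(p,p')=\big(H(p)-H(p')\big)\cdot(p-p'),\qquad\text{so that}\qquad G_p=g(p)(p-p')+H(p)-H(p').
\]
By Lemma \ref{bg}(1) and (2), on the background shock we have the identity of vector fields
\begin{equation}\label{Gp}
G_p(\pa\bar\Phi,p^-)\cdot\pa=\beta_0\,e^{-s}(\pa_y+\beta\pa_s),
\end{equation}
with constants $\beta_0,\beta>0$.

\section{Multiplier identities}

We call a symmetric tensor $\gamma^{ij}$ on $\cC$ \emph{adapted} if $\gamma^{yj}=0$ on $\{y=0\}$ for every direction $j$ tangent to $\{y=0\}$. In this section we consider the problem
\begin{equation}\label{lineta}
L\eta+\gamma^{ij}\nabla_i\nabla_j\eta=F,\qquad
(\pa_y\eta-\kappa\eta)\big|_{y=0}=0,\qquad
(\pa_y\eta+\beta\pa_s\eta)\big|_{y=1}=F_\Gamma .
\end{equation}
All integrals are taken at a fixed value of $s$, and a prime denotes $d/ds$. We write
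\[
I(s)=\int_M|\nabla\eta|^2+\eta^2,\qquad B(s)=\int_{y=1}|\nabla\eta|^2+\eta^2 .
\]

\begin{prop}\label{mult}
There are $\ve_*,c_0,C>0$, depending only on the background, with the following property. Let $\gamma\in C^1$ be adapted, with $|\gamma|+|\nabla\gamma|\le\ve_*$, and let $\eta\in C^2$ solve \eqref{lineta}. Then there is a function $\cE(s)$ with $C^{-1}I\le\cE\le CI$ and
\begin{equation}\label{diffineq}
\cE'+c_0(I+B)\le C\int_MF^2+C\int_{y=1}F_\Gamma^2 .
\end{equation}
\end{prop}

\begin{proof}
Set
\[
T=\int_M\alpha_0\eta_s^2,\qquad
V=\int_M\big(\alpha_1\eta_y^2+\alpha_2|\nabla_\omega\eta|^2\big)+\kappa\int_{y=0}\alpha_1\eta^2 .
\]
Since $\kappa>0$, integration in $y$ shows that $T+V$ is comparable to $I$, and that the integral of $\eta^2$ over either boundary is at most $CI$. Integrating by parts and using the condition on $\{y=0\}$, we find
\begin{align}
\int_ML\eta\;\eta_s&=\tfrac12(T+V)'+(d-1)T-\int_{y=1}\alpha_1\eta_y\eta_s,\label{I1}\\
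\int_ML\eta\;\eta&=\Big(\int_M\alpha_0\big(\eta\eta_s+\tfrac{d-1}2\eta^2\big)\Big)'-T+V-\int_{y=1}\alpha_1\eta_y\eta,\label{I2}\\
\int_ML\eta\;y\eta_y&=\Big(\int_M\alpha_0y\,\eta_s\eta_y\Big)'+\frac12\int_{y=1}\big(\alpha_2|\nabla_\omega\eta|^2-\alpha_0\eta_s^2-\alpha_1\eta_y^2\big)+O(I).\label{I3}
\end{align}
We use the multiplier
\[
\mathcal M\eta=X\eta+a_1\eta,\qquad X=\pa_s+a_2\,y\,\pa_y,\qquad 0<a_2\ll a_1\ll1 .
\]
Let $\cE_0$ be the sum of the differentiated quantities in \eqref{I1}, $a_1\times$\eqref{I2} and $a_2\times$\eqref{I3}. It is comparable to $I$ when $a_1$ and $a_2$ are small. Substituting $\eta_y=F_\Gamma-\beta\eta_s$ on $\{y=1\}$ gives
\begin{multline*}
\int_ML\eta\,\mathcal M\eta\ \ge\ \cE_0'+(d-1-a_1)T+a_1V-Ca_2I
+\int_{y=1}\Big((\alpha_1\beta-Ca_2)\eta_s^2+\tfrac12a_2\alpha_2|\nabla_\omega\eta|^2\Big)\\
-C\int_{y=1}\Big(a_1|\eta||\eta_s|+|F_\Gamma|\big(|\eta_s|+|\eta|+|F_\Gamma|\big)\Big),
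\end{multline*}
with $C$ independent of $a_1$ and $a_2$. The term containing $a_1|\eta||\eta_s|$ is at most $\frac14\int_{y=1}\alpha_1\beta\eta_s^2+Ca_1^2I$. Recall that $d\ge2$. We fix $a_1$ small, and then $a_2$ small compared with $a_1$. Since $\eta_y^2\le2F_\Gamma^2+2\beta^2\eta_s^2$ on the shock, we obtain, for some $c_1>0$,
\begin{equation}\label{unpert}
\int_ML\eta\,\mathcal M\eta\ \ge\ \cE_0'+c_1(I+B)-C\int_{y=1}F_\Gamma^2 .
\end{equation}

For the term involving $\gamma$ we use the identity
\[
\gamma^{ij}\nabla_i\nabla_j\eta\;\mathcal M\eta=\nabla_iJ^i+O(\ve_*)\big(|\nabla\eta|^2+\eta^2\big),\qquad
J^i=\gamma^{ij}\nabla_j\eta\,\mathcal M\eta-\tfrac12X^i\gamma^{jl}\nabla_j\eta\nabla_l\eta .
\]
The flux of $J$ through $\{y=1\}$ is $O(\ve_*B)$. On $\{y=0\}$ we have $X^y=0$, and since $\gamma$ is adapted,
\[
J^y=\gamma^{yy}\kappa\eta\,(\eta_s+a_1\eta)=\tfrac12\kappa\,\pa_s(\gamma^{yy}\eta^2)+O(\ve_*)\eta^2 .
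\]
It follows that
\[
\int_M\gamma^{ij}\nabla_i\nabla_j\eta\;\mathcal M\eta=\cE_1'+O(\ve_*)(I+B),\qquad
\cE_1=\int_MJ^s-\frac\kappa2\int_{y=0}\gamma^{yy}\eta^2=O(\ve_*I).
\]
Add this to \eqref{unpert}, set $\cE=\cE_0+\cE_1$, take $\ve_*$ small, and estimate $\int_MF\,\mathcal M\eta$ by Young's inequality.
\end{proof}

\section{The energy estimates}

The scale-invariant unknown is $u=e^{-s}\eta$. Set $\cL u=e^{-s}L(e^su)$ and $\cB u=\pa_yu+\beta(\pa_su+u)$, and consider
\begin{equation}\label{linu}
\cL u+\gamma\cdot\nabla^2u=f,\qquad (\pa_yu-\kappa u)\big|_{y=0}=0,\qquad \cB u\big|_{y=1}=f_\Gamma .
\end{equation}
Then $\eta=e^su$ solves \eqref{lineta} with $F=e^sf+O(\ve_*)(|\eta|+|\nabla\eta|)$ and $F_\Gamma=e^sf_\Gamma$. After decreasing $\ve_*$, we deduce from \eqref{diffineq} that there is $\lambda>0$, depending only on the background, such that
\begin{equation}\label{diffineq2}
\cE'+2\lambda\cE+\frac{c_0}2(I+B)\le Ce^{2s}\Big(\int_Mf^2+\int_{y=1}f_\Gamma^2\Big).
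\end{equation}
We fix
\[
\mu=1+\lambda/2 .
\]
A \emph{weight} is a positive function $m$ on $\R$ with $m(s')\le e^{\mu|s-s'|}m(s)$ for all $s,s'$. Let $Q_s=[s-1,s]\times M$, and let $\Sigma_s$ be the part of $Q_s$ where $y=1$. Given a weight $m$ and $s_1\in(-\infty,\infty]$, define
\begin{align*}
\|u\|_n&=\sup_{s\le s_1}\frac1{m(s)}\Big(\|u\|_{H^{n+1}(Q_s)}+\|(u,\nabla u)\|_{H^n(\Sigma_s)}\Big),\\
\langle f,f_\Gamma\rangle_n&=\sup_{s\le s_1}\frac1{m(s)}\Big(\|f\|_{H^n(Q_s)}+\|f_\Gamma\|_{H^n(\Sigma_s)}\Big).
\end{align*}
The constants below do not depend on $m$ or $s_1$.

\subsection{The estimate at lowest order}

\begin{lemma}\label{low}
Let $\gamma$ be as in Proposition \ref{mult}, and let $u\in C^2$ solve \eqref{linu} for $s\le s_1$. Suppose that $u$ and $\nabla u$ stay bounded as $s\to-\infty$. Then $\|u\|_0\le C\langle f,f_\Gamma\rangle_0$.
\end{lemma}

\begin{proof}
Multiply \eqref{diffineq2} by $e^{2\lambda s}$ and integrate over $(-\infty,s]$. There is no contribution from $-\infty$, since $\cE=O(e^{2s})$ there. On the left we keep only the integral of $I+B$ over $[s-1,s]$. After division by $e^{2(1+\lambda)s}$ this gives
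\[
\|u\|_{H^1(Q_s)}^2+\|(u,\nabla u)\|_{L^2(\Sigma_s)}^2\le C\sum_{j\ge0}e^{-2(1+\lambda)j}\,m(s-j)^2\,\langle f,f_\Gamma\rangle_0^2 .
\]
Since $m(s-j)\le e^{\mu j}m(s)$ and $\mu<1+\lambda$, the sum is at most $Cm(s)^2\langle f,f_\Gamma\rangle_0^2$.
\end{proof}

\subsection{The higher-order estimates}

We use the following classical existence theorem for linear mixed problems; see \cite{Ikawa1,Ikawa2,Sakamoto}. Consider a second-order operator on $\R\times M$ with smooth real coefficients. Assume that its principal part is given by a Lorentzian metric for which the slices $\{s=\text{const}\}$ are spacelike and the boundary is timelike. On each component of the boundary prescribe $(\mathbf n+\mathbf t+a)u$. Here $\mathbf n$ is the outward unit normal for this metric, $a$ is a smooth function, and $\mathbf t$ is a smooth tangent field which is either zero or future-directed and timelike. If the sources are smooth and vanish for $s\le s_0$, there is a unique smooth solution which vanishes for $s\le s_0$.

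\begin{prop}\label{high}
For each $N\ge4$ there are $\ve_N,C_N>0$ with the following property. Let $\gamma$ be smooth and adapted, with $\sup_s\|\gamma\|_{H^N(Q_s)}\le\ve_N$. Let $f,f_\Gamma$ be smooth and vanish for $s\le s_0$. Then \eqref{linu} has a unique smooth solution which vanishes for $s\le s_0$, and
\[
\|u\|_N\le C_N\langle f,f_\Gamma\rangle_N .
\]
\end{prop}

\begin{proof}
Since $\dim Q_s\le4$ and $N\ge4$, the space $H^{N-1}(Q_s)$ is an algebra of bounded functions, and $\gamma$ is small in $C^1$. On $\{y=0\}$ the field $\pa_y$ is normal for the metric of $\cL+\gamma\cdot\nabla^2$, because $\gamma$ is adapted. On $\{y=1\}$ the field $\pa_y+\beta\pa_s$ is a positive multiple of the outward normal plus a tangent field close to $\beta\pa_s$. The latter is future-directed and timelike. The classical theorem therefore gives the solution.

To prove the estimate we may assume that $s_1<\infty$, so that $\|u\|_N$ is finite. Let $Z^A$ be a product of at most $N$ of the fields $\pa_s$ and the rotations of $\Sp^{d-1}$. These commute with $\cL$ and with both boundary operators. Thus $Z^Au$ solves \eqref{linu} with sources $Z^Af-[Z^A,\gamma\cdot\nabla^2]u$ and $Z^Af_\Gamma$. Each term of the commutator contains at most $N$ derivatives of $\gamma$, at most $N+1$ derivatives of $u$, and at most $N+2$ in total. By the product estimate in $H^{N-1}$,
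\[
\big\|[Z^A,\gamma\cdot\nabla^2]u\big\|_{L^2(Q_s)}\le C\ve_N\|u\|_{H^{N+1}(Q_s)} .
\]
Lemma \ref{low} now gives
\begin{equation}\label{tang}
\sum_{|A|\le N}\|Z^Au\|_0\le C\langle f,f_\Gamma\rangle_N+C\ve_N\|u\|_N .
\end{equation}
The left side controls the boundary part of $\|u\|_N$. It also controls all derivatives of order at most $N+1$ in $Q_s$ which contain at most one $\pa_y$.

For the remaining derivatives we use the equation. It expresses $\alpha_1\pa_y^2u$ as $\gamma\cdot\nabla^2u-f$ plus derivatives of $u$ of order at most two which contain at most one $\pa_y$. Apply $\pa_y^jZ^A$ with $j+|A|\le N-1$, and argue by induction on $j$. This yields
\[
\|u\|_{H^{N+1}(Q_s)}\le C\sum_{|A|\le N}\|Z^Au\|_{H^1(Q_s)}+C\|f\|_{H^{N-1}(Q_s)}+C\ve_N\|u\|_{H^{N+1}(Q_s)} .
\]
Combining this with \eqref{tang} and taking $\ve_N$ small completes the proof.
\end{proof}

\section{The nonlinear equations and the main theorem}

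\subsection{The statement of the main theorem}

Fix an integer $k\ge2$. For data $(b,\varphi)$ as in Definition \ref{problem}, set
\begin{equation}\label{delta}
\delta(s)=\sum_{j\le k+5}\Big(\sup_\omega|\nabla^jb(s,\omega)|+\sup_{\theta,\omega}|\nabla^j\varphi(s,\theta,\omega)|\Big),\qquad
m(s)=\sup_{s'\in\R}e^{-\mu|s-s'|}\delta(s').
\end{equation}
The derivatives are taken in all the variables, including $s$. If $\delta$ is bounded and not identically zero, then $m$ is a weight, $\delta\le m$ and $\sup m=\sup\delta$.

\begin{theorem}\label{main}
For every background flow and every $k\ge2$ there are $\ve_0,\ve_1,C>0$ with the following property. If $\sup\delta\le\ve_0$, the problem of Definition \ref{problem} has a solution $(\zeta,\Phi)$ of class $C^k$, and
\begin{equation}\label{est}
|\nabla^j\zeta(\log\tau,\omega)|+\tau^{j-1}|\pa^j(\Phi-\bar\Phi)|\le C\,m(\log\tau)\qquad\text{in }D,\quad 0\le j\le k .
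\end{equation}
The gas is compressed across the outer boundary. This is the only solution for which the left side of \eqref{est} is at most $\ve_1$ for $j\le2$.
\end{theorem}

\begin{theorem}[The asymptotic behavior of the solution]\label{asymp}
Let $(\zeta,\Phi)$ be the solution of Theorem \ref{main}.
\begin{enumerate}
\item If $0<\mu'\le\mu$ and $\delta(s)=O(e^{-\mu's})$ as $s\to+\infty$, the left side of \eqref{est} is $O(\tau^{-\mu'})$ as $\tau\to\infty$.
\item Suppose that the translates $(b,\varphi)(\cdot+a)$ converge in $C^{k+5}_{\rm loc}$, as $a\to+\infty$, to smooth data which do not depend on $s$. Then the solution $(\zeta_\infty,\Phi_\infty)$ with these data is conical: $\zeta_\infty$ does not depend on $s$, and $\Phi_\infty$ is homogeneous of degree one. Moreover
\[
\zeta(\cdot+a)\to\zeta_\infty,\qquad e^{-a}\Phi(e^a\,\cdot)\to\Phi_\infty
\]
in $C^k$ on compact sets (for $\Phi$, compact subsets of the interior of the limiting region). The same holds at the vertex, as $a\to-\infty$.
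\end{enumerate}
\end{theorem}

\subsection{The equations on the fixed domain}

Throughout, $N=k+2$. Let $\chi_0,\chi_1$ be smooth functions of $y$ with values in $[0,1]$. We take $\chi_0=1$ near $0$ with support in $[0,\frac13]$, and $\chi_1=1$ near $1$ with support in $[\frac23,1]$.

Let $x_b(s,\omega)$ be the point with coordinates $(e^s,\theta_0+b(s,\omega),\omega)$. Let $\nu_b$ be the Euclidean unit conormal of the body at that point, directed into the gas, and write $x_0,\nu_0$ when $b=0$. Since $\bar g\,dy$ is a positive multiple of $\pa_y$, the relation \eqref{conormal} shows that
\[
\pa_y\bar x=\ell e^s\,\Pi\nu_0\qquad\text{on }\{y=0\},
\]
for a constant $\ell>0$. Define
\[
A=\chi_0(y)\Big(e^{-s}(x_b-x_0)+\ell y\,\Pi(\nu_b-\nu_0)\Big),\qquad A_*=-\chi_0(y)\,\ell y\,W_0\cdot(\nu_b-\nu_0).
\]
Given a function $u$ on $\cC$, we define a map $x:\cC\to\R^{1+d}$, and a function $\Phi$ on its image, by
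\begin{equation}\label{param}
\begin{aligned}
x&=\bar x+e^s\big(A+\chi_1u\,\be\big),\\
\Phi(x)&=\bar\Phi(\bar x)+e^s\big(A_*+(1-\chi_1)\Lambda u+\chi_1u\,\be\cdot p^-\big)+\chi_1\big(\Phi^-(x)-p^-\cdot x\big).
\end{aligned}
\end{equation}
Here $\Lambda$ and the cutoffs are evaluated at $y$. If $\sup\delta$ and $\|u\|_{C^1}$ are small, then in the coordinates $(\log\tau,\theta,\omega)$ the map $x$ is uniformly $C^1$-close to $\bar x$. It is therefore a diffeomorphism onto a region $D$ as in Definition \ref{problem}. It takes $\{y=0\}$ to the body, and it takes $\{y=1\}$ to a graph on which $\Phi=\Phi^-$.

\begin{lemma}\label{reduce}
Suppose that $\sup\delta$ and $\|u\|_{C^1}$ are small and that $u\in C^2$. Then \eqref{param} solves the problem of Definition \ref{problem} if and only if
\begin{equation}\label{nl}
\cL u+\gamma[u]\cdot\nabla^2u=f[u],\qquad(\pa_yu-\kappa u)\big|_{y=0}=0,\qquad\cB u\big|_{y=1}=f_\Gamma[u].
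\end{equation}
Here $\gamma[u]$, $f[u]$, $f_\Gamma[u]$ are smooth functions of the point of $\cC$ and of $(u,\nabla u)$, defined for $(u,\nabla u)$ in a fixed ball, with the following properties.
\begin{itemize}
\item[(N1)] We have $(\gamma,f,f_\Gamma)=(\gamma^0,f^0,f_\Gamma^0)+(\gamma^1,f^1,f_\Gamma^1)$. The first triple does not depend on $s$ or on the data. At $(u,\nabla u)=0$ the tensor $\gamma^0$ vanishes, and $f^0,f^0_\Gamma$ vanish together with their first derivatives. The second triple, with its derivatives of order at most $N$ in all variables, is bounded by $Cm(s)$.
\item[(N2)] If $\pa_yu=\kappa u$ on $\{y=0\}$, then $\gamma[u]$ is adapted.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The condition on the body.} On $\{y=0\}$ we have $\pa_yx=\ell e^s\Pi\nu_b$. Since the background slips along its own boundary, we also have $\pa_y(\bar\Phi\circ\bar x)=-\ell e^sW_0\cdot\nu_0$ there. Differentiating the second line of \eqref{param} in $y$ gives
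\[
\ell\,\Pi\nu_b\cdot\pa\Phi=-\ell\,W_0\cdot\nu_b+\pa_y(\Lambda u),\qquad\text{that is,}\qquad
\ell\,W\cdot\nu_b=\Lambda(\pa_yu-\kappa u).
\]
So the slip condition is exactly the second equation in \eqref{nl}.

\emph{The equation.} Write \eqref{param} as $x=\mathcal X(z,u)$ and $\Phi(x)=\mathcal Y(z,u)$, with $z\in\cC$. One differentiation expresses $\pa\Phi$ as a smooth function of $(z,u,\nabla u)$. A second gives
\[
\pa^2\Phi(\nabla_ix,\nabla_jx)=(\mathcal Y_u-\pa\Phi\cdot\mathcal X_u)\,\nabla_i\nabla_ju+\text{terms depending on }(z,u,\nabla u).
\]
Since $\pa_\alpha H^\alpha=g^{\alpha\beta}\pa_\alpha\pa_\beta\Phi$, the expression
\begin{equation}\label{expr}
-e^s\varpi\Lambda\;\big(\pa_\alpha H^\alpha(\pa\Phi)\big)\circ x
\end{equation}
is quasilinear in $u$. Its principal part is a scalar multiple of $g(\pa\Phi)$, written in the coordinates $z$. When the data vanish, \eqref{expr} has no explicit dependence on $s$, by homogeneity, and it vanishes at $u=0$.

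We compute its linearization there. Put $\eta=e^su$, and let $\psi$ be the first variation of $\Phi$ at a fixed point of $\R^{1+d}$. By \eqref{param},
\[
\psi+\chi_1\eta\,\be\cdot\pa\bar\Phi=(1-\chi_1)\Lambda\eta+\chi_1\eta\,\be\cdot p^-,\qquad\text{so that}\qquad\psi=\Lambda\eta .
\]
The motion of the point $x$ does not contribute to the variation of \eqref{expr}, because $\bar\Phi$ is an exact solution. By \eqref{ground}, the linearization is $-e^s\varpi\Lambda\dv(\bar g\,\pa\psi)=\cL u$. We define $\gamma$ and $f$ by writing \eqref{expr} as $\cL u+\gamma\cdot\nabla^2u-f$.

\emph{The condition on the shock.} On $\{y=1\}$ we have $\Phi=\Phi^-$, and $\pa\Phi-\pa\Phi^-$ is close to $\pa\bar\Phi-p^-\neq0$. It is therefore a conormal of this surface, and the second condition in \eqref{RH} is equivalent to $G(\pa\Phi,\pa\Phi^-)=0$. When the data vanish, $x=\bar x+\eta\be$ on $\{y=1\}$. The first variation of $\pa\Phi\circ x$ is then
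\[
\pa\psi+\eta\,\pa(\be\cdot\pa\bar\Phi)=\pa(\Lambda\eta)-\eta\,\pa\Lambda=\Lambda\,\pa\eta .
\]
By \eqref{Gp}, the linearization of $G$ is
\begin{equation}\label{linRH}
\Lambda\beta_0e^{-s}(\pa_y+\beta\pa_s)\eta=\Lambda\beta_0\,\cB u .
\end{equation}
We define $f_\Gamma$ by $G=\Lambda\beta_0(\cB u-f_\Gamma)$.

\emph{The properties (N1) and (N2).} Let the first triple in (N1) be the one obtained for zero data. We have just verified its stated properties. The data enter \eqref{nl} smoothly, through at most three derivatives of $b$ and at most two of $\varphi$. These are evaluated at points whose first coordinate is $s+O(1)$. Since $N+3=k+5$, the bound for the second triple follows.

Finally, suppose that $\pa_yu=\kappa u$ on $\{y=0\}$. Then $W\cdot\nu_b=0$, and by \eqref{conormal} the vector $g\nu_b$ is parallel to $\pa_yx$. As $dy$ is parallel to $\nu_b$, the components $g^{yj}$ with $j$ tangential vanish on $\{y=0\}$. The same is true of the principal part of $\cL$, and this proves (N2).
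\end{proof}

\subsection{The proof of the main theorem}

The theorems follow from the next result, which is proved in Section \ref{iter}.

\begin{prop}\label{fix}
Let $m$ be any weight, and let $(\gamma,f,f_\Gamma)$ satisfy (N1) and (N2). There are $\ve,\ve',R>0$, depending only on the background, on $N$ and on the constant in (N1), such that the following hold if $\sup m\le\ve$.
\begin{enumerate}
\item The system \eqref{nl} has a solution on $\cC$ with $\|u\|_{H^{N+1}(Q_s)}\le Rm(s)$ for all $s$.
\item For any $s_1\le\infty$, it has at most one solution on $\{s\le s_1\}$ with $\|u\|_{C^2}\le\ve'$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
If the data vanish, the background is a solution. Otherwise, let $u$ be given by Proposition \ref{fix}(1). Since $\dim Q_s\le4$, the space $H^{N+1}(Q_s)$ embeds compactly in $C^k(Q_s)$. Thus $|\nabla^ju|\le Cm(s)$ for $j\le k$, and by Lemma \ref{reduce} the formulas \eqref{param} define a solution.

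The functions $e^{-s}(x-\bar x)$ and $e^{-s}(\Phi-\bar\Phi)\circ x$ depend smoothly on $u$ and the data, and they vanish with them. So their derivatives of order at most $k$ are $O(m(s))$. Since $\log\tau=s+O(1)$, this gives \eqref{est}. The compression across the shock is a strict inequality for the background, and it persists.

Conversely, let $(\zeta,\Phi)$ be a solution for which the left side of \eqref{est} is at most $\ve_1$ for $j\le2$. Extend $\Phi$ across the shock so that this bound holds with $C\ve_1$. For each $z\in\cC$, consider the scalar equation $\Phi(\mathcal X(z,u))=\mathcal Y(z,u)$. The derivative in $u$ of the difference of its two sides is close to $-e^s\Lambda$. The implicit function theorem therefore gives a solution $u$ with $\|u\|_{C^2}\le C(\ve_1+\ve_0)$.

The image of $\{y=1\}$ lies in $\{\Phi=\Phi^-\}$. Near $\theta=\theta_1$ this set is a single graph, by Lemma \ref{bg}(2), so it is the given shock. Hence $(\zeta,\Phi)$ has the form \eqref{param}, and $u$ solves \eqref{nl}. Uniqueness follows from Proposition \ref{fix}(2), if $\ve_1$ and then $\ve_0$ are small enough.
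\end{proof}

\begin{proof}[Proof of Theorem \ref{asymp}]
In case (1), the definition \eqref{delta} gives $m(s)=O(e^{-\mu's})$, and we apply \eqref{est}. In case (2), the limiting data satisfy the hypothesis of Theorem \ref{main}. The corresponding solution $u_\infty$ of \eqref{nl} is invariant under translations in $s$, by uniqueness. The translates $u(\cdot+a)$ are bounded in $H^{N+1}_{\rm loc}$, and so they are precompact in $C^k_{\rm loc}$. Any limit point is a small solution of \eqref{nl} with the limiting data, and hence equals $u_\infty$. The conclusion follows from \eqref{param}.
\end{proof}

\section{The iteration}\label{iter}

\begin{proof}[Proof of Proposition \ref{fix}]
We first record a pointwise estimate for differences. Suppose that $u$, $\tilde u$ and $v$ are at most $r$ in $C^2$, with $r$ small. By (N1),
\begin{equation}\label{lip}
\big|f[u]-f[\tilde u]\big|+\big|(\gamma[u]-\gamma[\tilde u])\cdot\nabla^2v\big|\le C(r+\ve)\big(|u-\tilde u|+|\nabla(u-\tilde u)|\big).
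\end{equation}
The same bound holds for $f_\Gamma[u]-f_\Gamma[\tilde u]$ on the shock. Also, $\gamma[u]$ is $O(r+\ve)$ in $C^1$.

\emph{Uniqueness.} Let $u$ and $\tilde u$ be two solutions as in (2). Their difference solves \eqref{linu} with the tensor $\gamma[u]$, which is adapted by (N2), and with sources bounded by \eqref{lip}. Lemma \ref{low}, with the constant weight, gives
\[
\|u-\tilde u\|_0\le C(\ve'+\ve)\|u-\tilde u\|_0<\infty .
\]
Hence $u=\tilde u$ if $\ve$ and $\ve'$ are small.

\emph{Existence.} We take $s_1=\infty$. Fix $s_0\in\R$, and let $\chi$ be a smooth function which vanishes on $(-\infty,0]$ and equals one on $[1,\infty)$. For the moment we multiply $f^1$ and $f^1_\Gamma$ by $\chi(s-s_0)$. This preserves (N1), uniformly in $s_0$. Set $u_0=0$, and let $u_{n+1}$ be the solution, vanishing for $s\le s_0$, of
\[
\cL u_{n+1}+\gamma[u_n]\cdot\nabla^2u_{n+1}=f[u_n],\qquad(\pa_y-\kappa)u_{n+1}\big|_{y=0}=0,\qquad\cB u_{n+1}\big|_{y=1}=f_\Gamma[u_n].
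\]
Suppose that $u_n$ is smooth, vanishes for $s\le s_0$, satisfies the condition on $\{y=0\}$, and obeys $\|u_n\|_N\le R$, where $R\ge1$ and $R\ve$ is small. Then the sources are smooth and vanish for $s\le s_0$, and $\gamma[u_n]$ is adapted. The pair $(u_n,\nabla u_n)$ has norm at most $Rm(s)$ in both $H^N(Q_s)$ and $H^N(\Sigma_s)$. By (N1) and the composition estimates in these algebras,
\[
\sup_s\|\gamma[u_n]\|_{H^N(Q_s)}\le C_1R\ve,\qquad\langle f[u_n],f_\Gamma[u_n]\rangle_N\le C_1(1+R^2\ve),
\]
with $C_1\ge1$ independent of $R$. Take $R=2C_1\max(C_N,1)$, and then $\ve$ so small that $R^2\ve\le1$ and $C_1R\ve\le\ve_N$. Proposition \ref{high} shows that $u_{n+1}$ exists and has the same properties as $u_n$.

The difference $u_{n+1}-u_n$ solves \eqref{linu} with the tensor $\gamma[u_n]$ and the sources
\[
f[u_n]-f[u_{n-1}]-\big(\gamma[u_n]-\gamma[u_{n-1}]\big)\cdot\nabla^2u_n,\qquad f_\Gamma[u_n]-f_\Gamma[u_{n-1}].
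\]
By \eqref{lip} and Lemma \ref{low},
\[
\|u_{n+1}-u_n\|_0\le CR\ve\,\|u_n-u_{n-1}\|_0 .
\]
For small $\ve$ the sequence therefore converges in $H^1_{\rm loc}$. Being bounded in $H^{N+1}_{\rm loc}$, it also converges in $C^2_{\rm loc}$. The limit solves the truncated system and satisfies $\|u\|_{H^{N+1}(Q_s)}\le Rm(s)$. This bound does not depend on $s_0$. As $s_0\to-\infty$, a subsequence converges in $C^2_{\rm loc}$ to a solution of \eqref{nl} with the same bound.
\end{proof}

The same proposition continues a flow which is given on a slab, without any assumption about how that flow was produced.

\begin{theorem}\label{cauchy}
There is $\ve_2>0$ with the following property. Suppose that $\sup\delta\le\ve_2$, and let $u^0$ be a smooth solution of \eqref{nl} on $\{0\le s\le2\}$ with $r:=\|u^0\|_{C^{k+4}}\le\ve_2$. Then the restriction of $u^0$ to $\{1\le s\le2\}$ extends to a solution on $\{s\ge1\}$, and
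\[
|\nabla^ju|\le C\big(m(s)+re^{-\mu s}\big),\qquad j\le k .
\]
\end{theorem}

\begin{proof}
With $\chi$ as above, let $v=\chi(s)u^0$, extended by zero to $s<0$. This function satisfies the condition on $\{y=0\}$. It satisfies the other two equations of \eqref{nl} on $\{s\le2\}$ up to smooth errors, which vanish for $1\le s\le2$. Extend the errors by zero to $s>2$. Their derivatives of order at most $N$ are bounded by $C\tilde m(s)$, where $\tilde m(s)=m(s)+re^{-\mu|s|}$.

Add the errors to $f^1$ and $f^1_\Gamma$. The resulting system satisfies (N1) and (N2) with the weight $\tilde m$, and it agrees with \eqref{nl} for $s\ge1$. By Proposition \ref{fix}(1) it has a solution $u$ with the stated bounds. By Proposition \ref{fix}(2), $u=v$ for $s\le2$.
\end{proof}

\appendix
\section{The background flows}\label{app}

Let $\rho^-<\rho^+$ be the densities ahead of and behind the background shock, and let $j$ be the mass flux through it. By \eqref{RH} and Bernoulli's law, the function
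\begin{equation}\label{hug}
\rho\mapsto\frac{j^2}{2\rho^2}+h(\rho)
\end{equation}
takes the same value at $\rho^-$ and at $\rho^+$. Its derivative is $(\rho^2c^2-j^2)/\rho^3$, and $\rho c$ is strictly increasing. Hence $|j|<\rho^+c(\rho^+)$. That is, the normal velocity relative to the shock is subsonic behind it. In this appendix a prime denotes $d/d\theta$ unless we say otherwise.

\begin{proof}[Proof of Lemma \ref{bg} for the cone]
The velocity has the spherical components $U$ and $V=U'$. Its cylindrical components are
\[
v_r=U\sin\theta+V\cos\theta,\qquad v_z=U\cos\theta-V\sin\theta .
\]
With $K=U+V'$, the equations \eqref{steady} give
\begin{equation}\label{TM}
\Big(1-\frac{V^2}{c^2}\Big)K=-\frac{v_r}{\sin\theta},\qquad v_r'=K\cos\theta,\qquad v_z'=-K\sin\theta,\qquad h(\rho)'=-VK .
\end{equation}
On the shock we have $U=q\cos\theta_1>0$ and $V=-(\rho^-/\rho^+)\,q\sin\theta_1\in(-c,0)$. The jump in the velocity is $a\,e_\theta$, where $a=(1-\rho^-/\rho^+)\,q\sin\theta_1>0$ and $e_\theta$ is the unit vector in the direction of increasing $\theta$. The jump in $H$ is $(\rho^+-\rho^-)\,U\,S/\tau$. This proves (2), and it shows that $v_r=a\cos\theta_1>0$ and $\Lambda=a\sin\theta_1>0$ at $\theta_1$.

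Now let $\theta$ decrease from $\theta_1$. As long as $U>0$, $v_r>0$ and $-c<V<0$, we have $K<0$ by \eqref{TM}. Then $U$, $v_r$, $V$ and $\rho$ all increase, the speed decreases, and $c$ does not decrease. So these inequalities can fail only when $V$ reaches zero. This happens at some $\theta_0>0$, since $v_r(\theta_1)\le v_r<U\sin\theta$ while $V<0$.

Thus $V^2<c^2$ and $K<0$ on $[\theta_0,\theta_1]$. The first inequality gives $\bar g(d\theta,d\theta)=\rho\tau^{-2}(1-V^2/c^2)>0$. In an orthonormal basis of the meridian plane, the determinant of $\bar g$ is $\rho^2(1-|\pa\bar\Phi|^2/c^2)$, which is negative because the flow is supersonic. This proves (1). Finally $\Lambda'=-v_z'=K\sin\theta<0$, which proves (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{bg} for the piston]
The radial velocity is $v=U'$, and $\Lambda=\theta v-U$. The equations \eqref{unsteady} give
\[
\big(c^2-(\theta-v)^2\big)v'=-\frac{(d-1)c^2v}\theta,\qquad h(\rho)'=(\theta-v)v' .
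\]
On the shock we have $U=0$, $v=(1-\rho^-/\rho^+)\theta_1>0$ and $0<\theta_1-v<c$. Hence $\pa\bar\Phi=tv\,d\theta$ there, and the jump in $H$ is $(\rho^+-\rho^-)S/t$. This proves (2), and it shows that $\Lambda(\theta_1)>0$.

As long as $v>0$ and $0<\theta-v<c$, we have $v'<0$. As $\theta$ decreases, $v$ and $\rho$ therefore increase while $\theta-v$ decreases, and $\theta-v$ reaches zero at some $\theta_0>v(\theta_1)$. On $[\theta_0,\theta_1]$ we obtain
\[
\bar g(d\theta,d\theta)=\rho t^{-2}\big(1-(\theta-v)^2/c^2\big)>0,\qquad\Lambda'=\theta v'<0 .
\]
The determinant of $\bar g$ in the basis $dt,d|x'|$ is $-\rho^2/c^2<0$. This proves (1) and (3).
\end{proof}

The signs which give stability also describe the set of cones to which Theorem \ref{main} applies. Fix a supersonic stream, with Mach angle $\theta_M$. By the shape of \eqref{hug}, each $\theta_1\in(\theta_M,\pi/2)$ determines a unique $\rho^+>\rho^-$, which depends smoothly on $\theta_1$. The argument above then determines the flow and the cone angle $\theta_0$. These also depend smoothly on $\theta_1$, since $V'=K-U<0$ at $\theta_0$.

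\begin{prop}\label{unique}
The shock angles $\theta_1$ for which the flow is supersonic on $[\theta_0,\theta_1]$, if there are any, form an interval with left endpoint $\theta_M$. On this interval $d\theta_0/d\theta_1>0$. In particular, a given stream and cone admit at most one background flow.
\end{prop}

\begin{proof}
At such an angle, let $\psi=\pa\bar\Phi/\pa\theta_1$. This function is axisymmetric and homogeneous of degree one, so $\psi=\Lambda e^sE(y)$ for some $E$. It solves the linearized equation and the linearized jump conditions. By \eqref{ground} and \eqref{linRH}, with $d=2$,
\[
\pa_y(\alpha_1\pa_yE)=2\alpha_0E,\qquad\pa_yE(1)=-\beta E(1).
\]
Differentiating $[\Phi]=0$ in $\theta_1$ and using Lemma \ref{bg}(2) gives $E(1)<0$. It follows from the equation that $E<0$ and $\pa_yE>0$ on $[0,1]$.

On the cone, therefore, $\psi<0$ and $\pa_y\psi=\Lambda e^s(\pa_yE-\kappa E)>0$. There $\pa_y$ is a positive multiple of $e_\theta$. Differentiating $V(\theta_0)=0$ in $\theta_1$, and using $V'(\theta_0)<0$, gives $d\theta_0/d\theta_1>0$. The speed on the cone is $U(\theta_0)$, and its derivative in $\theta_1$ is $\psi/\tau<0$.

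The speed is smallest on the cone. By Bernoulli's law, the flow is thus supersonic throughout exactly when $U(\theta_0)$ exceeds a fixed critical value. Since $U(\theta_0)$ is a decreasing function of $\theta_1$ wherever this holds, the condition persists as $\theta_1$ decreases to $\theta_M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASY} L.~Abbrescia, J.~Speck and D.~Yu, Two global stability theorems for small-data 3D compressible Euler solutions: unique maximal globally hyperbolic developments with gradient-blowup \& smooth global existence in the entire spacetime, arXiv:2609.08158.

\bibitem{CKZ} G.-Q.~Chen, J.~Kuang and Y.~Zhang, Stability of conical shocks in the three-dimensional steady supersonic isothermal flows past Lipschitz perturbed cones, \emph{SIAM J. Math. Anal.} 53 (2021).

\bibitem{Chen} S.~Chen, Existence of stationary supersonic flows past a pointed body, \emph{Arch. Ration. Mech. Anal.} 156 (2001).

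\bibitem{CXY} S.~Chen, Z.~Xin and H.~Yin, Global shock waves for the supersonic flow past a perturbed cone, \emph{Comm. Math. Phys.} 228 (2002).

\bibitem{CF} R.~Courant and K.~O.~Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.

\bibitem{CY} D.~Cui and H.~Yin, Global supersonic conic shock wave for the steady supersonic flow past a cone: polytropic gas, \emph{J. Differential Equations} 246 (2009).

\bibitem{GR} D.~Ginsberg and I.~Rodnianski, The stability of irrotational shocks and the Landau law of decay, arXiv:2403.13568.

\bibitem{Godin} P.~Godin, Global shock waves in some domains for the isentropic irrotational potential flow equations, \emph{Comm. Partial Differential Equations} 22 (1997).

\bibitem{HZ} D.~Hu and Y.~Zhang, Global conic shock wave for the steady supersonic flow past a curved cone, \emph{SIAM J. Math. Anal.} 51 (2019).

\bibitem{Ikawa1} M.~Ikawa, Mixed problems for hyperbolic equations of second order, \emph{J. Math. Soc. Japan} 20 (1968).

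\bibitem{Ikawa2} M.~Ikawa, A mixed problem for hyperbolic equations of second order with a first order derivative boundary condition, \emph{Publ. Res. Inst. Math. Sci.} 5 (1969).

\bibitem{KWYY} S.~Klainerman, Q.~Wang, S.~Yang and P.~Yu, Inevitable shock formation for 3-D compressible Euler flows, arXiv:2608.09843.

\bibitem{LWY1} J.~Li, I.~Witt and H.~Yin, On the global existence and stability of a three-dimensional supersonic conic shock wave, \emph{Comm. Math. Phys.} 329 (2014).

\bibitem{LWY2} J.~Li, I.~Witt and H.~Yin, Global multidimensional shock waves for 2-D and 3-D unsteady potential flow equations, \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem{LL} W.-C.~Lien and T.-P.~Liu, Nonlinear stability of a self-similar 3-dimensional gas flow, \emph{Comm. Math. Phys.} 204 (1999).

\bibitem{MT} A.~Majda and E.~Thomann, Multi-dimensional shock fronts for second order wave equations, \emph{Comm. Partial Differential Equations} 12 (1987).

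\bibitem{Sakamoto} R.~Sakamoto, \emph{Hyperbolic Boundary Value Problems}, Cambridge University Press, 1982.

\bibitem{Taylor} G.~I.~Taylor, The air wave surrounding an expanding sphere, \emph{Proc. Roy. Soc. London A} 186 (1946).

\bibitem{TM} G.~I.~Taylor and J.~W.~Maccoll, The air pressure on a cone moving at high speeds, \emph{Proc. Roy. Soc. London A} 139 (1933).

\bibitem{Wang} Q.~Wang, On global dynamics of 3-D irrotational compressible fluids, arXiv:2407.13649.

\bibitem{WZ} Z.~Wang and Y.~Zhang, Steady supersonic flow past a curved cone, \emph{J. Differential Equations} 247 (2009).

\bibitem{XY} Z.~Xin and H.~Yin, Global multidimensional shock wave for the steady supersonic flow past a three-dimensional curved cone, \emph{Anal. Appl.} 4 (2006).

\end{thebibliography}
\end{document}
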